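\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bY}{\mathbb{Y}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Aut}{Aut}
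\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Wall-crossing formulas for Kazhdan--Lusztig polynomials]{Wall-crossing formulas for Kazhdan--Lusztig polynomials\\ and their leading coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Temperley--Lieb diagrams give nonrecursive access to the leading coefficients $\mu(x,w)$ of Kazhdan--Lusztig polynomials when $x$ and $w$ are fully commutative. We obtain closed formulas in symmetric groups far outside this range. A pair $x\le w$ is described by a matrix of block sizes and a difference pattern. For every pattern, and all block sizes outside a bounded neighborhood of finitely many hyperplanes, we express $P_{x,w}$ as a coefficient of an explicit product. The leading coefficient vanishes except near one of these hyperplanes, and at generic points there it is a coefficient of a refined Donaldson--Thomas invariant. All Betti numbers of coprime moduli spaces of representations of acyclic quivers arise in this way.
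\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Kazhdan--Lusztig polynomials $P_{x,w}$ of a Coxeter group were introduced in 1979~\cite{KL79}. Their leading coefficients $\mu(x,w)$ are the edge weights of the $W$-graph, and they drive the recursion that computes the polynomials. It is a basic problem to describe these numbers without running that recursion.

One approach passes to Graham's generalized Temperley--Lieb algebra~\cite{Graham}. Green~\cite{Green07} showed that, under suitable hypotheses, a Jones-type trace on this algebra yields $\mu(x,w)$ for fully commutative $x$ and $w$. Ernst~\cite{Ernst} developed his diagram calculus in type $\widetilde C_n$ with this application in view. In symmetric groups, however, fully commutative pairs only produce the values $0$ and $1$~\cite{Green09}. The classical closed formulas for $P_{x,w}$, such as those of~\cite{BW,LS}, also concern permutations of special shapes.

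For general pairs there are alternating sums over chains in the Bruhat order~\cite{Brenti}, but the values of $\mu$ remain poorly understood. McLarnan and Warrington~\cite{MW} found the first values greater than $1$ in symmetric groups. Warrington~\cite{Warrington} observed that many such examples are built from monotone blocks, and asked for nonvanishing criteria and closed formulas on a family of block permutations. Recently Goertzen, Lacabanne, Tubbenhauer and Vaz~\cite{GLTV} proved that the values grow at least exponentially with the rank.

In this paper we allow arbitrary shapes and instead take the sizes of the blocks to be generic. A pair $x\le w$ is encoded by a matrix $a$ of block sizes and by the difference $d$ of the two rank functions. We fix any $d$ and let $a$ vary. Theorem~\ref{thm:product} gives a product formula for $P_{x,w}$ whenever $a$ lies outside a bounded neighborhood of finitely many hyperplanes. Proposition~\ref{prop:stable} shows that $\mu(x,w)$ can be nonzero only near one of them. Our main result, Theorem~\ref{thm:main}, determines $\mu(x,w)$ at generic points there: it is a coefficient of a refined Donaldson--Thomas invariant, given by a closed formula. Theorem~\ref{thm:quiver} then identifies the Betti numbers of every coprime moduli space of representations of an acyclic quiver with leading coefficients. The picture resembles Lusztig's generic polynomials for affine Weyl groups~\cite{Lusztig}, with block sizes in the role of translations.

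The proof joins two known constructions. The first is Nakajima's computation of multiplicities from $t$-analogs of $q$-characters~\cite{Nak03,Nak04}. Lemma~\ref{lem:Y} and the case $\bU=1$ of Lemma~\ref{lem:KL} are versions of his results, which we prove in our conventions. The second is the refactorization of products of quantum dilogarithms, developed by Reineke~\cite{Reineke}, Kontsevich and Soibelman~\cite{KS}, and Keller~\cite{Keller}. Related links appear in work on cluster algebras~\cite{HL,Qin}, and Meinhardt and Reineke~\cite{MR} use large framings to compare Donaldson--Thomas invariants with intersection cohomology. The main new step is the two-sided degree estimate of Lemma~\ref{lem:K}. It shows that one conjugation replaces the whole recursion.

Section~\ref{sec:prelim} sets up block permutations. Section~\ref{sec:modules} treats modules on a grid, and encodes quiver representations in them by means of ribbon diagrams. Section~\ref{sec:torus} introduces the series in our formulas and interprets them as counts of modules. The main results are proved in Section~\ref{sec:main}, and Section~\ref{sec:closing} records what remains open.

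\section{Preliminaries}\label{sec:prelim}

\subsection{Degrees and unitriangular matrices}

Put $q=v^2$ and $\{k\}=v^k-v^{-k}$. We expand rational functions in $\Q((v^{-1}))$. We write $\deg f$ for the largest exponent of $v$ in $f$, and $[v^k]f$ for a coefficient. Elements of $\Q[v+v^{-1}]$ are called \emph{balanced}. For $x\le w$ set
\[
p_{x,w}=v^{\ell(x)-\ell(w)}P_{x,w}(q).
\]
If $x<w$, then $\deg p_{x,w}<0$ and $\mu(x,w)=[v^{-1}]p_{x,w}$.

Let $\I$ be a finite subset of some $\N^k$, ordered componentwise. We consider matrices $H$ over $\Q((v^{-1}))$, indexed by $\I$, with $H(e,e)=1$ and with $H(e,e')=0$ unless $e\le e'$. Such a matrix is \emph{small} if its off-diagonal entries have negative degree. It is \emph{balanced} if its entries are balanced.

\begin{lemma}\label{lem:split}
Each such $H$ factors uniquely as $H=H'H''$, with $H'$ small and $H''$ balanced.
\begin{enumerate}
\item If $\rho$ is linear and $\deg H(e,e')\le\rho(e'-e)$ for all $e\le e'$, then $H'$, $H''$ and their inverses satisfy the same bounds.
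\item If $H_0$ is another such matrix and all entries of $(H-H_0)(H_0'')^{-1}$ have degree at most $-2$, then $H'=H(H_0'')^{-1}$ and $[v^{-1}]H'=[v^{-1}]H_0'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every series $f$ is uniquely the sum of a series of negative degree and a balanced element, and both have degree at most $\deg f$. Apply this inductively to
\[
H'(e,e')+H''(e,e')=H(e,e')-\sum_{e<f<e'}H'(e,f)H''(f,e').
\]
This gives the factorization. It also gives (1), because the bounds are preserved by products and inverses. In (2), the matrix $H(H_0'')^{-1}=H_0'+(H-H_0)(H_0'')^{-1}$ is small, so uniqueness applies.
\end{proof}

\subsection{Block permutations}

Fix $n\ge2$. A \emph{size matrix} is an $n\times n$ matrix $a=(a_p)$ with entries in $\N$. Let $N$ be the sum of its entries and $\min a$ the least entry. Cut $N\times N$ matrices into blocks according to the row and column sums of $a$. Let $w_a\in S_N$ be the longest permutation whose matrix has $a_p$ ones in block $p$. Every permutation has this form, since we may take $n=N$.

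Put $\bi=(1,0)$, $\bj=(0,1)$ and $\one=(1,1)$. A \emph{cell} is an element of $\{1,\dots,n-1\}^2$. A \emph{pattern} is a function $e$ from the cells to $\N$, extended by zero to $\Z^2$. We put $|e|=\sum_c e_c$ and identify a set of cells with its indicator function. A \emph{weight} is a linear form $\phi(e)=\sum_c\phi_ce_c$. Define an integer matrix $a[e]$ by
\[
a[e]_p=a_p-e_p+e_{p-\bi}+e_{p-\bj}-e_{p-\one}.
\]
Thus each unit of $e_c$ lowers the two diagonal entries of a $2\times2$ submatrix by one and raises the other two. The rank function $r_a(c)=\sum_{p\le c}a_p$ satisfies $r_{a[e]}=r_a-e$. By the rank criterion for the Bruhat order~\cite{BB}, two size matrices with the same row and column sums satisfy $w_a\le w_b$ if and only if $b=a[d]$ for a pattern $d$.

We will use the forms
\begin{gather*}
\chi(e,f)=\sum_ce_c(f_c-f_{c+\bi}-f_{c+\bj}+f_{c+\one}),\qquad
\langle e,f\rangle=\chi(e,f)-\chi(f,e),\\
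\alpha_a(e)=\sum_ca_ce_c,\qquad \beta_a(e)=\sum_ca_{c+\one}e_c,\\
\theta_a=\beta_a-\alpha_a,\qquad \ell_a(e)=\alpha_a(e)+\beta_a(e)-\chi(e,e).
\end{gather*}
The weight $\theta_a$ records how the block sizes change along diagonals. Expanding the definitions gives
\begin{equation}\label{eq:shift}
\theta_{a[e]}(f)=\theta_a(f)+\langle e,f\rangle,\qquad |\langle e,f\rangle|\le|e||f|.
\end{equation}

\subsection{Flag varieties}\label{subsec:flags}

Fix a flag $F_1\subseteq\dots\subseteq F_n$ with $\dim F_i=r_a(i,n)$. Its stabilizer acts on the variety of flags $G_1\subseteq\dots\subseteq G_n=F_n$ with $\dim G_j=r_a(n,j)$. The orbits $O_b$ are indexed by the size matrices with the same row and column sums as $a$, and are defined by $\dim(F_i\cap G_j)=r_b(i,j)$. Point stabilizers are connected. By~\cite{KL80}, the intersection complex of $\overline{O_b}$ has pure stalks, and its stalk along $O_a$ has Poincar\'e polynomial $P_{w_a,w_b}$.

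Given a pattern $e$, put $r=r_a-e$. Let $Z_e$ be the variety of families of subspaces $(V_{ij})_{1\le i,j\le n}$, increasing in both indices, with $\dim V_{ij}=r(i,j)$ and $V_{in}=F_i$ (compare~\cite{Cibotaru}). It maps to the flag variety by $G_j=V_{nj}$. Choose $V_{ij}$ between $V_{i-1,j}$ and $V_{i,j+1}$, for decreasing $j$ and increasing $i$, with $V_{0j}=0$. This shows that $Z_e$ is either empty or a tower of Grassmann bundles of dimension
\[
\Delta(r)=\sum_{i\le n,\ j<n}\bigl(r(i,j)-r(i-1,j)\bigr)\bigl(r(i,j+1)-r(i,j)\bigr).
\]
The variety $Z_0$ maps into $\overline{O_a}$, bijectively over $O_a$, so $\Delta(r_a)=\dim O_a$. At $r=r_a$, the derivative of $\Delta$ with respect to $r(c)$ is $-a_c-a_{c+\one}$ for each cell $c$. Also $\Delta(e)=-\chi(e,e)$. Therefore
\begin{equation}\label{eq:dim}
\Delta(r_a-e)=\dim O_a+\ell_a(e).
\end{equation}

\section{Modules on a grid}\label{sec:modules}

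A \emph{module} is a finite dimensional vector space $M=\bigoplus_cM_c$, graded by the cells, with commuting operators $A$ and $B$ of degrees $\bi$ and $\bj$. Its dimension is a pattern, and we write $\phi(M)$ for $\phi(\dim M)$. Following King~\cite{King}, we call $M$ \emph{$\phi$-semistable} if $\phi(M)=0$ and $\phi(M')\ge0$ for every submodule $M'$. We use the same definition for quiver representations. A weight $\phi$ is \emph{monotone on $d$} if $\phi_c\le\phi_{c+\one}$ whenever $d_c$ and $d_{c+\one}$ are both nonzero.

\subsection{Extensions}

\begin{lemma}\label{lem:ext}
Let $M'$ and $M''$ be modules of dimensions $s$ and $t$. Let $X=\bigoplus_pX_p$ have dimension $a$, and let $I:X\to M'$ have degree zero. Consider maps $A^\sharp,B^\sharp:M''\to M'$ and $J:M''\to X$, of degrees $\bi$, $\bj$ and $\one$, such that
\[
A'B^\sharp+A^\sharp B''-B'A^\sharp-B^\sharp A''+IJ=0.
\]
Suppose that no nonzero homomorphism $\psi:M'\to M''$ of degree $-\one$ satisfies $\psi I=0$. Then the solutions form a vector space of dimension $\beta_a(t)-\chi(t,s)+\sum_cs_ct_c$.
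\end{lemma}

\begin{proof}
The left side is a linear function of $(A^\sharp,B^\sharp,J)$ with values in the maps $M''\to M'$ of degree $\one$. Under the trace pairing, the annihilator of its image consists of the maps $\psi$ with $\psi A'=A''\psi$, $\psi B'=B''\psi$ and $\psi I=0$. Hence the function is onto, and we subtract dimensions.
\end{proof}

\subsection{Ribbon diagrams}\label{subsec:ribbons}

Let $\Gamma$ be a quiver without oriented cycles or isolated vertices, with arrows $1,\dots,m$. Put $c_k=(10k,-10k)$. Give the tail of arrow $k$ the \emph{mark} $c_k$. Give its head the two marks $c_k+(-5,1)$ and $c_k+(1,-5)$.

List the marks of a vertex $u$ by increasing first coordinate, so that their second coordinates decrease. The \emph{ribbon} $R_u$ is the lattice path that goes from each mark to the next by steps $+\bi$ followed by steps $-\bj$. We prolong it at both ends. It enters the first mark by steps $-\bj$, from the nearest such point with second coordinate $3$ modulo $5$. It leaves the last mark by steps $+\bi$, until the first coordinate is $3$ modulo $5$.

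Near $c_k$, the ribbons of the tail ($t$) and the head ($h$) look as follows. Here $\times$ lies on both, and $c_k$ is the second diagonal position.
\[
\begin{matrix}
\cdot&\cdot&h&\cdot\\
\cdot&t&\times&t\\
h&\times&h&\cdot\\
\cdot&t&\cdot&\cdot
\end{matrix}
\]
The two straight runs that meet at $c_k+\one$ touch other ribbons only as shown. All other runs lie on lines whose constant coordinate is divisible by $5$, and no line carries two runs. This gives two properties of the union $R$ of the ribbons.
\begin{enumerate}
\item[(R1)] A point of $R$ lies on at most two ribbons. If it lies on two, both pass straight through it, and we call it a \emph{crossing}. Crossings are not adjacent, and two crossings on one run are at distance at least $4$. Adjacent points of $R$ are consecutive on a ribbon.
\item[(R2)] Suppose that $c$ and $c+\one$ lie in $R$. Then either $c=c_k$ for some $k$, or one of $c+\bi$, $c+\bj$ is a crossing and the other lies outside $R$.
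\end{enumerate}
After a translation, $R$ is a set of cells for $n=10m$.

Let $\gamma$ be a dimension vector of $\Gamma$ with positive entries, and let $\zeta$ be an integral linear form on dimension vectors. We call $(\gamma,\zeta)$ \emph{coprime} if $\zeta(\gamma)=0$ and $\zeta(\gamma')\ne0$ for $0<\gamma'<\gamma$. This forces $\gamma$ to be primitive.

\begin{lemma}\label{lem:ribbon}
Let $(\gamma,\zeta)$ be coprime and put $d=\sum_u\gamma_uR_u$. There is an integral weight $\phi$ with the following properties.
\begin{enumerate}
\item It is monotone on $d$, with $\phi(d)=0$ and $\phi(e)\ne0$ for $0<e<d$.
\item Over any field, the groupoid of $\phi$-semistable modules of dimension $d$ is equivalent to that of $\zeta$-semistable representations of dimension $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Orient each step of each ribbon toward increasing coordinates. Give it flow $2$ if it touches a crossing, and flow $1$ otherwise. Let $\kappa_c$ be the inflow at $c$ minus the outflow. Then $\kappa(R_u)=0$ for all $u$. At a crossing $c$ we have $\kappa_c=0$, and by (R1) the weight $\kappa$ is negative at $c-\bi$ and $c-\bj$ and positive at $c+\bi$ and $c+\bj$. By (R2),
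\begin{equation}\label{eq:kappa}
\kappa_c<0<\kappa_{c+\one}\quad\text{whenever }c,\,c+\one\in R.
\end{equation}

Let $M$ have dimension $d$. Call the cells of $R$ that are not crossings \emph{plain}. Successive plain cells on a ribbon are joined by a map $A$, $B$, $A^2$ or $B^2$, which we call a \emph{link}. We call $AB:M_{c_k}\to M_{c_k+\one}$ a \emph{port}. By (R2) and commutativity, a composite of two steps that turns at a crossing is a port or is zero. So a family of subspaces at the plain cells that is preserved by links and ports extends to a submodule with the same value of $\kappa$.

Suppose that $M$ is $\kappa$-semistable. The links of $R_u$ form a representation $L_u$ of a quiver of type $A$, of constant dimension $\gamma_u$. Any subrepresentation of $L_u$, together with the full spaces on all ribbons strictly downstream of $u$ in $\Gamma$, is preserved by links and ports. It therefore has $\kappa\ge0$. Since $\kappa(L_u)=0$, each indecomposable summand of $L_u$ has $\kappa=0$. These summands are intervals, and on a proper initial interval $\kappa$ is plus or minus a flow. Hence the $\gamma_u$ summands containing the first cell have full length. They exhaust $L_u$, so all links are invertible.

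Now suppose only that all links are invertible. At a crossing $c$, the composite
\[
M_{c-\bi}\oplus M_{c-\bj}\longrightarrow M_c\longrightarrow M_{c+\bi}\oplus M_{c+\bj}
\]
is triangular with invertible diagonal blocks. By dimension, the first map is an isomorphism. Thus $M$ is determined by its links and ports. Conversely, any links and ports define a module, since (R2) lists all the relations. After identifying the spaces along each ribbon by the links, the ports form a representation of $\Gamma$. This is an equivalence of groupoids.

For a submodule $M'$ of such an $M$, the number $\kappa(M')$ is the sum over links of the flow times the increase of $\dim M'$ along the link. It is nonnegative, and it vanishes exactly when $M'$ comes from a subrepresentation.

Regard $\zeta$ as a weight supported on the first cells of the ribbons. Since $d$ is primitive, there is an integral weight $\eta$ with $\eta(d)=0$ and $\eta(e)\ne0$ for $0<e<d$. Put $\phi=T^2\kappa+T\zeta+\eta$ for a large integer $T$. On patterns $e\le d$, the sign of $\phi$ is that of the first nonzero value among $\kappa$, $\zeta$ and $\eta$. Now (1) follows from~\eqref{eq:kappa}, and (2) follows from the preceding three paragraphs.
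\end{proof}

\section{The quantum torus}\label{sec:torus}

\subsection{Two explicit products}

Consider formal $\Q(v)$-linear series in symbols $z^{a,e}$, where $a$ is a size matrix and $e$ is a pattern, with multiplication
\[
z^{a,e}z^{a',e'}=v^{\theta_a(e')-\theta_{a'}(e)+\langle e,e'\rangle}z^{a+a',e+e'}.
\]
Write $z^e=z^{0,e}$. For a series $\bU$ in the $z^e$, let $\bU(e)$ be the coefficient of $z^e$.

A \emph{strip} is a set of cells $[k,l]\times\{j\}$. Order the strips lexicographically by $(k,l,-j)$, and define the ordered product
\[
\bA=\prod_{\sigma}^{\longrightarrow}\bE(z^\sigma),\qquad
\bE(z)=\sum_{m\ge0}\frac{v^{m^2}z^m}{|\GL_m(\F_q)|}=\exp\sum_{k\ge1}\frac{(-1)^{k-1}z^k}{k\{k\}}.
\]
The last equality is Euler's identity.

We identify a matrix position $p$ with the corresponding matrix unit. A \emph{Young diagram at $p$} is a lower set, possibly empty, in the set of cells $c\ge p$. Define
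\[
\bY_p=\sum_\lambda z^{p,\lambda},\qquad \bY_a=\prod_p^{\longrightarrow}\bY_p^{\,a_p}.
\]
The sum is over the Young diagrams at $p$, and the product is in lexicographic order.

\subsection{Refactorization}

Let $\mathfrak g$ consist of the series $\sum_{e\ne0}g_ez^e/\{\gcd e\}$ with each $g_e$ balanced. Call a series $\bU$ in the $z^e$ \emph{tame} if $\bU(0)=1$ and $\deg\bU(e)\le|e|^2$ for all $e$. By~\eqref{eq:shift}, the tame series form a group. It contains $\bA$.

\begin{lemma}\label{lem:group}
The space $\mathfrak g$ is a Lie algebra, and $\bA$ lies in the group $\G=\exp\mathfrak g$. For $\bU\in\G$,
\[
\bU^{-1}z^{a,e}\bU=\sum_fh(a[e],f)\,z^{a,e+f},
\]
where $h(a[e],f)$ is balanced and depends only on $\bU$, $a[e]$ and $f$.
\end{lemma}

\begin{proof}
We have $[z^e,z^f]=\{\langle e,f\rangle\}z^{e+f}$. Let $k$, $l$ and $m$ be the greatest common divisors of the entries of $e$, $f$ and $e+f$. Then $kl$ divides $\langle e,f\rangle$, and $\gcd(k,l)$ divides $m$. Comparing roots shows that $\{\langle e,f\rangle\}\{m\}/(\{k\}\{l\})$ is balanced, so $\mathfrak g$ is a Lie algebra. It contains each $\log\bE(z^\sigma)$. Finally,
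\[
[z^{a,e},z^f]=\{\theta_{a[e]}(f)\}\,z^{a,e+f},
\]
and $\{\theta_{a[e]}(f)\}/\{\gcd f\}$ is balanced.
\end{proof}

\begin{lemma}\label{lem:factor}
For each weight $\phi$ there is a unique factorization $\bA=\bA_-\bA_0\bA_+$ into series with constant term $1$ whose other terms $z^e$ satisfy $\phi(e)<0$, $\phi(e)=0$ and $\phi(e)>0$, respectively. The factors are tame and lie in $\G$. Explicitly,
\begin{equation}\label{eq:minus}
\bA_-^{-1}=\sum(-1)^k\bA(e_1)\cdots\bA(e_k)\,z^{e_1}\cdots z^{e_k},
\end{equation}
summed over sequences of $k\ge0$ nonzero patterns with $\phi(e_1+\dots+e_j)<0$ for $1\le j\le k$. If $d\ne0$ and $\phi(d)=0$, then
\begin{equation}\label{eq:zero}
\bA_0(d)=\sum(-1)^{k-1}v^{\sum_{i<j}\langle e_i,e_j\rangle}\bA(e_1)\cdots\bA(e_k),
\end{equation}
summed over decompositions $d=e_1+\dots+e_k$ into nonzero patterns with $\phi(e_1+\dots+e_j)<0$ for $1\le j<k$.
\end{lemma}

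\begin{proof}
The sign of $\phi$ splits $\mathfrak g$ into three graded subalgebras. Existence inside $\G$, and uniqueness among all series, follow by induction on $|e|$. Let $\bU$ be the right side of~\eqref{eq:minus}. The terms of $\bU\bA$ with $\phi<0$ cancel in pairs, so $\bU=\bA_-^{-1}$ and $\bU\bA=\bA_0\bA_+$. The terms with $\phi=0$ give~\eqref{eq:zero}. Tameness follows from these formulas.
\end{proof}

Formula~\eqref{eq:zero} is Reineke's inversion formula~\cite{Reineke}. For $d\ne0$ with $\phi(d)=0$, we define the \emph{refined Donaldson--Thomas invariant}
\[
\Omega_\phi(d)=(v-v^{-1})\,(\log\bA_0)(d).
\]
If $\phi$ vanishes on no pattern $0<e<d$, this is simply $(v-v^{-1})\bA_0(d)$.

\subsection{Counting modules}

In this subsection modules are over $\F_q$, and $v=\sqrt q$. An identity or a degree bound for rational functions may be checked at these values. Put $\GL_e=\prod_c\GL_{e_c}(\F_q)$.

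\begin{lemma}\label{lem:A}
We have $\bA(e)=v^{\chi(e,e)}\sum_M|\Aut M|^{-1}$, where $M$ runs over the isomorphism classes of modules of dimension $e$.
\end{lemma}

\begin{proof}
With respect to $A$ alone, a module is a direct sum of strips, with multiplicities $m_\sigma$. Its automorphisms as such are the invertible $A$-linear maps of degree zero, and the choices of $B$ are the $A$-linear maps of degree $\bj$. The space of maps from an interval $[k,l]$ to an interval $[k',l']$ has dimension one if $k'\le k\le l'\le l$, and is zero otherwise.

Let $\sigma$ precede $\tau$. There is then no nonzero map $\sigma\to\tau$ of degree $0$ or $\bj$. If $\tau=[k,l]\times\{j\}$, we have
\[
\chi(\tau,\sigma)=\sigma_{(k,j)}-\sigma_{(l+1,j)}-\sigma_{(k,j+1)}+\sigma_{(l+1,j+1)}.
\]
This is the dimension of the maps $\tau\to\sigma$ of degree $0$ minus that of the maps of degree $\bj$. So the modules with given multiplicities contribute
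\[
\prod_\sigma|\GL_{m_\sigma}(\F_q)|^{-1}\prod_{\sigma<\tau}q^{-m_\sigma m_\tau\chi(\tau,\sigma)}
\]
to the sum. Since $\chi(\sigma,\sigma)=1$, multiplication by $v^{\chi(e,e)}$ gives the corresponding term of $\bA(e)$.
\end{proof}

Let $X$ be a graded space of dimension $a$. Let $P^a$ be the free module with $P^a_c=\bigoplus_{p\le c}X_p$, on which $A$ and $B$ act by inclusions. Let $Q_a(e)$ be the number of submodules $V\subseteq P^a$ with $\dim P^a/V=e$. Equivalently, $Q_a(e)$ counts, up to isomorphism, the modules $M$ of dimension $e$ with a degree zero map $I:X\to M$ whose image generates $M$.

\begin{lemma}\label{lem:Y}
We have $\bY_a=\sum_ev^{-\ell_a(e)}Q_a(e)z^{a,e}$.
\end{lemma}

\begin{proof}
Write $a=a'+p$, where $p$ is the last position with $a_p>0$. A submodule of $P^{a'}\oplus P^p$ is given by submodules $V'\subseteq P^{a'}$ and $V''\subseteq P^p$ and a homomorphism $V''\to M'=P^{a'}/V'$. Put $s=\dim M'$. The dimension of $P^p/V''$ is a Young diagram $\lambda$ at $p$, and it determines $V''$.

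The module $V''$ has generators at its minimal cells $g_1,\dots,g_r$, listed by increasing first coordinate, and relations at the joins $g_i\vee g_{i+1}$. By the choice of $p$, each map $M'_{g_i}\to M'_{g_i\vee g_{i+1}}$, which is a power of $A$, is onto. The relations therefore impose independent conditions, and the homomorphisms form a space of dimension
\[
\sum_is_{g_i}-\sum_is_{g_i\vee g_{i+1}}=s_p-\chi(\lambda,s).
\]
Since $\ell_p(\lambda)=0$ and $\beta_{a'}(\lambda)=0$, we have
\[
-\ell_a(s+\lambda)+2\bigl(s_p-\chi(\lambda,s)\bigr)=-\ell_{a'}(s)+\theta_{a'}(\lambda)-\theta_p(s)+\langle s,\lambda\rangle.
\]
So the series for $a$ is the series for $a'$ multiplied on the right by $\bY_p$.
\end{proof}

The next lemma is the key estimate. Note the absolute value.

\begin{lemma}\label{lem:K}
Write $\bK_a=\bA^{-1}\bY_a=\sum_eK_a(e)z^{a,e}$. Then $K_a(0)=1$, and for $e\ne0$,
\[
\deg K_a(e)\le|e|^2-|\theta_a(e)|-2\max(0,\,\min a-|e|).
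\]
\end{lemma}

\begin{proof}
Write $\bY_a=\bS z^{a,0}$. By Lemma~\ref{lem:Y}, $\bS(e)=v^{\chi(e,e)}q^{-\alpha_a(e)}Q_a(e)$. This is the sum in Lemma~\ref{lem:A}, with each $M$ weighted by the probability that a random $I:X\to M$ generates it. A random map $X_c\to M_c$ fails to be onto with probability at most $q^{e_c-a_c}$. Hence
\[
\deg\bigl(\bA(e)-\bS(e)\bigr)\le|e|^2-2\max(0,\,\min a-|e|).
\]
Now $\bK_a=\bigl(1-\bA^{-1}(\bA-\bS)\bigr)z^{a,0}$, the series $\bA^{-1}$ is tame, and $z^ez^{a,0}=v^{-\theta_a(e)}z^{a,e}$. This proves the bound with $\theta_a(e)$ in place of $|\theta_a(e)|$.

We obtain the other sign by duality. Fix a graded space $M$ of dimension $e$. Let $W_a(e)$ count the quadruples
\[
A,B:M\to M,\qquad I:X\to M,\qquad J:M\to X,
\]
of degrees $\bi,\bj,0,\one$, such that $AB-BA+IJ=0$ and $JgI=0$ for every word $g$ in $A$ and $B$. Put
\[
\bW_a=\sum_ev^{-\ell_a(e)}\frac{W_a(e)}{|\GL_e|}z^{a,e}.
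\]
Given a quadruple, let $M'$ be the smallest subspace that contains the image of $I$ and is preserved by $A$ and $B$. Then $J$ vanishes on $M'$, so $M'$ and $M''=M/M'$ are modules, of dimensions $s$ and $t$, say. Since $I$ generates $M'$, Lemma~\ref{lem:ext} counts the remaining data. The stabilizer of $M'$ in $\GL_e$ has order $|\GL_s||\GL_t|q^{\sum s_ct_c}$. It follows that
\[
\frac{W_a(e)}{|\GL_e|}=\sum_{s+t=e}Q_a(s)\,v^{-\chi(t,t)}\bA(t)\,q^{\beta_a(t)-\chi(t,s)}.
\]
Since
\[
-\ell_a(s+t)-\chi(t,t)+2\beta_a(t)-2\chi(t,s)=-\ell_a(s)+\theta_a(t)+\langle s,t\rangle,
\]
this says that $\bW_a=\bY_a\bA$. Thus $\bK_a=\bA^{-1}\bW_a\bA^{-1}$.

Let $*$ rotate size matrices and patterns by a half turn. Then $\alpha_{a^*}(e^*)=\beta_a(e)$ and $\chi(e^*,f^*)=\chi(f,e)$. So $z^{a,e}\mapsto z^{a^*,e^*}$ extends linearly to an anti-automorphism. Transposition sends a quadruple to the quadruple $(A^t,B^t,J^t,-I^t)$ for the rotated dimensions. Hence $\bW_a^*=\bW_{a^*}$, and in the same way $\bA^*=\bA$. It follows that $K_a(e)=K_{a^*}(e^*)$. Since $\theta_{a^*}(e^*)=-\theta_a(e)$, the first paragraph now gives the bound with the other sign.
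\end{proof}

\begin{lemma}\label{lem:HN}
If $\phi$ is monotone on $d$ and $\phi(d)=0$, then $\bA_0(d)=v^{\chi(d,d)}\sum_M|\Aut M|^{-1}$, where $M$ runs over the isomorphism classes of $\phi$-semistable modules of dimension $d$.
\end{lemma}

\begin{proof}
We consider only dimensions at most $d$. The Harder--Narasimhan filtration gives each module a unique three-step filtration of the following kind. All nonzero quotients of the bottom factor have $\phi<0$, the middle factor is semistable, and all nonzero submodules of the top factor have $\phi>0$.

Let $M'$ be the bottom or middle factor, and let $M''$ be the part of the module above it. Suppose that $\psi:M'\to M''$ is a nonzero homomorphism of degree $-\one$. Monotonicity gives
\[
0\le\phi(\operatorname{im}\psi)\le\phi(M'/\ker\psi)\le0,
\]
and one of the outer inequalities is strict. So no such $\psi$ exists.

By Lemma~\ref{lem:ext} with $X=0$, the extensions of $M''$ by $M'$, counted with automorphisms, number $q^{-\chi(t,s)}$, where $s=\dim M'$ and $t=\dim M''$. With the normalization of Lemma~\ref{lem:A}, this factor becomes $v^{\langle s,t\rangle}$. Hence $\bA$ is the product of the generating series of the three classes, from bottom to top. The result follows from uniqueness in Lemma~\ref{lem:factor}.
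\end{proof}

\section{Main results}\label{sec:main}

Throughout this section, $d\ne0$ is a pattern and $D=|d|$. We assume that $a$ and $a[d]$ are size matrices, and put $x=w_a$ and $w=w_{a[d]}$.

\subsection{Preparatory lemmas}

Let $\I$ be the set of patterns $e\le d$ for which $a[e]$ is a size matrix. We have $\min a[e]\ge\min a-D$, so $\I$ contains every $e\le d$ when $\min a\ge D$. For $\bU\in\G$, define a matrix $H_\bU$ indexed by $\I$ by
\[
H_\bU(e,e+f)=\text{the coefficient of }z^{a[e],f}\text{ in }\bU^{-1}\bY_{a[e]}\bU.
\]

\begin{lemma}\label{lem:KL}
For every $\bU\in\G$, the small factor of $H_\bU$ is the Kazhdan--Lusztig matrix:
\[
H_\bU'(e,e')=p_{w_{a[e]},\,w_{a[e']}}.
\]
\end{lemma}

\begin{proof}
Let $e'\le d$ be any pattern, not necessarily in $\I$, and let $\pi$ be the map from $Z_{e'}$ to the flag variety. If $G_\bullet\in O_{a[e]}$, then the spaces $F_i\cap G_j$ form the free module $P^{a[e]}$. So the fiber of $\pi$ over $G_\bullet$ is empty unless $e\le e'$, in which case it has $Q_{a[e]}(e'-e)$ points.

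The variety $Z_{e'}$ is smooth and projective. By the decomposition theorem~\cite{BBD}, the direct image of its constant sheaf, shifted by the dimension, is a sum of shifted intersection complexes of orbit closures. The local systems are trivial by equivariance, and the graded multiplicities are balanced by Verdier duality. The stalks are pure, so the polynomial that counts the points of a fiber is its Poincar\'e polynomial.

Take stalks along $O_{a[e]}$ and use~\eqref{eq:dim} and Lemma~\ref{lem:Y}. We find that the coefficient of $z^{a[e],e'-e}$ in $\bY_{a[e]}$ is
\[
\sum_{f\in\I,\ e\le f\le e'}p_{w_{a[e]},\,w_{a[f]}}\;g(f,e'),
\]
where $g(f,e')$ is balanced and independent of $e$. By Lemma~\ref{lem:group}, conjugation by $\bU$ multiplies the array $g$ on the right by a balanced matrix. Restricting the columns to $\I$ gives the factorization of $H_\bU$.
\end{proof}

\begin{lemma}\label{lem:terms}
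Let $\bA=\bU\bV$, with $\bU,\bV\in\G$ tame. Then $H_\bU(e,e+f)$ is the sum, over $f=f_1+f_2+f_3$, of the terms
\[
v^{\theta_{a[e]}(f_3)-\theta_{a[e]}(f_1)+\sum_{i<j}\langle f_i,f_j\rangle}\;\bV(f_1)\,K_{a[e]}(f_2)\,\bU(f_3).
\]
Each term has degree at most
\[
D|f|-\theta_a(f_1)-|\theta_a(f_2)|+\theta_a(f_3).
\]
If $f_2\ne0$, we may subtract $2(\min a-2D)$ from this bound.
\end{lemma}

\begin{proof}
We have $\bU^{-1}\bY_{a[e]}\bU=\bV\bK_{a[e]}\bU$, which gives the expansion. Now apply tameness and Lemma~\ref{lem:K}. The quadratic contributions total at most $|f|^2$. By~\eqref{eq:shift}, replacing $\theta_{a[e]}$ by $\theta_a$ costs at most $|e||f|$. Finally $|e|+|f|\le D$.
\end{proof}

\subsection{The product formula}

\begin{theorem}\label{thm:product}
Suppose that $|\theta_a(e)|>D|e|$ for every pattern $0<e\le d$. Factor $\bA$ with respect to $\phi=\theta_a$. Then $v^{\ell(x)-\ell(w)}P_{x,w}(q)$ is the coefficient of $z^{a,d}$ in
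\[
\prod_p^{\longrightarrow}\bigl(\bA_-^{-1}\,\bY_p\,\bA_-\bigr)^{a_p}.
\]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:terms} with $\bU=\bA_-$ and $\bV=\bA_0\bA_+$. In a nonzero term, $\theta_a(f_1)\ge0\ge\theta_a(f_3)$. So the term has degree at most $D|f|-\sum_i|\theta_a(f_i)|$, which is negative for $f\ne0$. Thus $H_\bU$ is small. By Lemma~\ref{lem:KL}, $H_\bU(0,d)=p_{x,w}$.
\end{proof}

In degrees at most $d$, the factors $\bA_-^{-1}\bY_p\bA_-$ depend only on the signs of the numbers $\theta_a(e)$. By Lemma~\ref{lem:group} they can be specialized at $v=1$, where they commute. So within each sign chamber, in the range of the theorem, the Verma multiplicity $P_{x,w}(1)$ is a polynomial of degree at most $D$ in the block sizes.

\subsection{Leading coefficients}

The following statements need no genericity.

\begin{proposition}\label{prop:stable}
\begin{enumerate}
\item If $\mu(x,w)\ne0$, then $|\theta_a(d)|\le D^2+1$.
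\item If $\min a\ge4D^2$, then $\mu(x,w)$ depends only on $d$ and $\theta_a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:terms} with $\bU=1$ and with $\bU=\bA$. The entry in position $(e,e+f)$ has degree at most $D|f|-\theta_a(f)$ and $D|f|+\theta_a(f)$, respectively. By Lemmas~\ref{lem:split}(1) and~\ref{lem:KL}, $\deg p_{x,w}\le D^2-|\theta_a(d)|$. This proves (1).

For (2), take $\phi=\theta_a$ and $\bU=\bA_-$. Let $H_0$ be the part of $H_\bU$ formed by the terms with $f_2=0$. It depends only on $d$ and $\theta_a$, and its entries have degree at most $D|f|$. So the entries of $(H_0'')^{-1}$ have degree at most $D^2$. Those of $H_\bU-H_0$ have degree at most $D^2-2(4D^2-2D)\le-3D^2$. By Lemma~\ref{lem:split}(2), $\mu(x,w)=[v^{-1}]H_0'(0,d)$.
\end{proof}

For fixed $d$, the nonzero leading coefficients therefore lie on finitely many parallel hyperplanes in the space of block sizes. The next theorem applies on each of them, outside a bounded neighborhood of finitely many smaller affine subspaces.

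\begin{theorem}\label{thm:main}
Suppose that $\min a\ge8D^2$, and that $|\theta_a(e)|\ge8D^2$ for every pattern $e\le d$ that is not a rational multiple of $d$. Put
\[
\phi(e)=\theta_a(e)-\frac{|e|}{D}\,\theta_a(d).
\]
If $|\theta_a(d)|\le2D^2$, then
\[
\mu(x,w)=[v^{\theta_a(d)}]\;\Omega_\phi(d).
\]
Otherwise $\mu(x,w)=0$.
\end{theorem}

\begin{proof}
The last assertion follows from Proposition~\ref{prop:stable}(1), so assume $|\theta_a(d)|\le2D^2$. On patterns $e\le d$, the weight $\phi$ vanishes on the multiples of $d$, and elsewhere it has the sign of $\theta_a$. Apply Lemma~\ref{lem:terms} with $\bU=\bA_-$ and $\bV=\bA_0\bA_+$. The terms with $f_2=f_3=0$ and $\phi(f_1)=0$ form the matrix
\[
H_0(e,e+f)=v^{-\theta_{a[e]}(f)}\bA_0(f).
\]
In every nonzero term, $\theta_a(f_1)\ge-2D^2$ and $\theta_a(f_3)\le0$. In a term outside $H_0$, we also have $\theta_a(f_1)\ge8D^2$, or $\theta_a(f_3)\le-8D^2$, or $f_2\ne0$. So the entries of $H_\bU-H_0$ have degree at most $-5D^2$.

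If $f$ is a multiple of $d$, then $|\theta_a(f)|\le2D|f|$. So the entries of $H_0$ have degree at most $3D|f|$, and those of $(H_0'')^{-1}$ have degree at most $3D^2$. Lemmas~\ref{lem:split}(2) and~\ref{lem:KL} give
\[
\mu(x,w)=[v^{-1}]H_0'(0,d).
\]

Write $d=kd_0$ with $d_0$ primitive. The matrix $H_0$ is block diagonal, and one block is indexed by $0,d_0,\dots,kd_0$. Since $\langle d_0,d_0\rangle=0$, this block is the Toeplitz matrix of the series
\[
h(t)=\sum_{j=0}^kv^{-j\theta_a(d_0)}\bA_0(jd_0)\,t^j\pmod{t^{k+1}}.
\]
Write $\log h=h_1+h_2$, where the coefficients of $h_1$ have negative degree and those of $h_2$ are balanced. Then $h=\exp(h_1)\exp(h_2)$ is the factorization of Lemma~\ref{lem:split}. Products of two or more coefficients of $h_1$ have degree at most $-2$. So $\mu(x,w)$ is the coefficient of $v^{-1}t^k$ in $h_1$.

Let $L$ be the coefficient of $t^k$ in $\log h$. Since $h_2$ has balanced coefficients,
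\[
\mu(x,w)=[v^{-1}]L-[v]L=[v^0]\,(v-v^{-1})L.
\]
By definition, $(v-v^{-1})L=v^{-\theta_a(d)}\Omega_\phi(d)$.
\end{proof}

\begin{example}
Let $n=3$, and let $d$ consist of the cells $c=(1,1)$ and $c'=(2,2)$. Then $\bA(c)=\bA(c')=1/\{1\}$, $\bA(d)=v/\{1\}^2$ and $\langle c,c'\rangle=1$. Formula~\eqref{eq:zero} gives $\Omega_\phi(d)=0$ if $\phi(c)<0$, and $\Omega_\phi(d)=1$ if $\phi(c)>0$. So in the range of Theorem~\ref{thm:main}, we have $\mu(x,w)=1$ if $a_{11}=a_{33}<a_{22}$, and $\mu(x,w)=0$ otherwise.
\end{example}

\subsection{Quiver moduli}

Let $\Gamma$ be a quiver as in Section~\ref{subsec:ribbons}, and let $(\gamma,\zeta)$ be coprime. Suppose that $\zeta$-semistable representations of dimension $\gamma$ exist. They then have a smooth connected projective moduli space $\M$~\cite{King}, whose dimension we denote by $\nu$. By~\cite{Reineke}, its odd Betti numbers vanish, and
\begin{equation}\label{eq:reineke}
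(q-1)\sum_E|\Aut E|^{-1}=\sum_jb_{2j}(\M)q^j,
\end{equation}
where $E$ runs over the isomorphism classes of these representations over $\F_q$.

\begin{theorem}\label{thm:quiver}
Let $\Gamma$ have $m$ arrows, put $n=10m$, and let $d$ and $\phi$ be as in Lemma~\ref{lem:ribbon}. Let $\xi$ be an integral weight with $\xi(d)=1$. For all sufficiently large integers $T$, all $0\le j\le\nu$, and all size matrices $a$ with
\[
\theta_a=T\phi+(2j-\nu)\xi,\qquad\min a\ge8D^2,
\]
we have
\[
\mu(w_a,w_{a[d]})=b_{2j}(\M).
\]
\end{theorem}

Such matrices exist, since we may solve for $a$ along each diagonal and then add a constant.

\begin{proof}
By Lemmas~\ref{lem:ribbon} and~\ref{lem:HN} and by~\eqref{eq:reineke},
\[
\Omega_\phi(d)=v^{\chi(d,d)-1}\sum_jb_{2j}(\M)v^{2j}.
\]
This element is balanced, because $\log\bA_0\in\mathfrak g$ and $d$ is primitive. So it equals $\sum_jb_{2j}(\M)v^{2j-\nu}$. Tameness of $\bA_0$ gives $\nu\le D^2+1$, so $\theta_a(d)=2j-\nu$ has absolute value at most $2D^2$.

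For large $T$ the hypotheses of Theorem~\ref{thm:main} hold. The weight used there has the same signs as $\phi$ on all patterns $e\le d$, so it gives the same invariant.
\end{proof}

\begin{example}
Let $\Gamma$ have two vertices and $m$ parallel arrows. For $\gamma=(1,k)$, the moduli space is a Grassmannian. The leading coefficient in Theorem~\ref{thm:quiver} is then the number of partitions of $j$ that fit in a $k\times(m-k)$ rectangle.
\end{example}

The number of blocks in Theorem~\ref{thm:quiver} does not depend on $\gamma$. This has the following consequence.

\begin{corollary}
The numbers $\mu(x,w)$ are unbounded on pairs of permutations that each have at most $29$ left descents and at most $29$ right descents.
\end{corollary}

\begin{proof}
Take three parallel arrows and $\gamma=(k,k+1)$, so that $n=30$. The moduli space has dimension $k^2+k$. By~\cite{Weist}, its Euler characteristic is
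\[
\frac{3}{(k+1)(2k+3)}\binom{4k+6}{k}.
\]
So its largest Betti number tends to infinity with $k$. Each $w_a$ has at most $n-1$ ascents on either side. Now use $\mu(x,w)=\mu(w_0w,w_0x)$, where $w_0$ is the longest permutation~\cite{KL79}.
\end{proof}

\section{Closing remarks}\label{sec:closing}

Kazhdan--Lusztig polynomials are unchanged by passing to a standard parabolic subgroup. Our formulas therefore apply to the type $A$ parabolic subgroups of all classical finite and affine Weyl groups, including those of type $\widetilde C_n$. They do not address the existence of Jones-type traces.

The formulas have two limitations. First, they do not cover block sizes that are close to several walls at once, and this includes most pairs in which all blocks have size one. When the blocks are large, Proposition~\ref{prop:stable} reduces these cases to a function of $d$ and $\theta_a$, for which we have no formula as simple as Theorem~\ref{thm:main}.

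Second, \eqref{eq:minus} and~\eqref{eq:zero} contain signs. We expect, but have not proved, that the factors $\bA_-^{-1}\bY_p\bA_-$ are quantum theta functions in the sense of~\cite{DM,GHKK}. If so, Theorem~\ref{thm:product} would express generic Kazhdan--Lusztig polynomials as positive counts of broken lines.

\end{document}
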